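# On the factor two in the Davenport–Schmidt bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The uniform exponents of approximation to the first $n$ powers of a transcendental real number $\xi$ govern the corresponding inhomogeneous problems. The known upper bounds for them are asymptotically twice the lower bounds given by the box principle. We lower this factor two in most degrees, for every $\xi$. We also lower it in all large degrees, unless $\xi$ is a $T$-number whose Mahler exponents grow very irregularly. The main new tool is a bound for the height of the minimal relation between three polynomials that are small at $\xi$.

## 1. Introduction and results.

Bugeaud and Laurent [4] showed that the exponent of inhomogeneous approximation by a system of linear forms is at least the reciprocal of the uniform exponent of the transposed system, with equality for almost all targets. Their principal example is given by the successive powers of a real number. There the uniform exponents are known only up to a factor two, and this factor is our subject.

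Throughout, $\xi$ is a transcendental real number, and $H(P)$ is the largest absolute value of the coefficients of a polynomial $P$. For $n\ge1$, let $w_n=w_n(\xi)$ be the supremum of the $w$ such that
$$H(P)\le X,\qquad |P(\xi)|\le X^{-w}$$
has a non-zero solution $P\in\mathbf Z[T]$ of degree at most $n$, for arbitrarily large $X$. Requiring a solution for all large $X$ defines $\hat w_n$. Let $\hat\lambda_n$ be the supremum of the $\lambda$ such that
$$|x_0|\le X,\qquad \max_{1\le i\le n}|x_0\xi^i-x_i|\le X^{-\lambda}\tag{1}$$
has a non-zero solution $x\in\mathbf Z^{n+1}$ for all large $X$.

The box principle and the theorems of Davenport and Schmidt [7] and Laurent [8] give
$$n\le\hat w_n\le 2n-1,\qquad \frac1n\le\hat\lambda_n\le\frac1{\lceil n/2\rceil}.\tag{2}$$
Roy [12] showed that the lower bounds can be exceeded when $n=2$. The upper bounds have been refined several times, see [1, 5, 13]. For large $n$, the best estimates that we know in the literature are
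$$\hat w_n\le 2n-cn^{1/3},\qquad 1/\hat\lambda_n\ge n/2+c\sqrt n,$$
with $c>0$ absolute. They are due to Poëls [10] and to Poëls and Roy [11], respectively. Neither changes the leading term of (2).

Our first result gives a saving of order $n$ whenever $w_n$ is of order $n$.

**Theorem 1.** *For every transcendental real number $\xi$ and every $n\ge1$, we have*
$$\hat w_n\le 2n-\frac{n^2}{25\,w_n}.$$

Read as a lower bound for $w_n$, this is an inequality of Jarník type: $w_n/\hat w_n$ tends to infinity as $\hat w_n/n$ tends to $2$, uniformly in $n$. For arbitrary points of $\mathbf R^n$ with uniform exponent at most $2n$, the optimal lower bound for this ratio is only $1+O(1/n)$, by Marnat and Moshchevitin [9].

**Corollary 1.** *We have*
$$\limsup_{n\to\infty}\frac{\hat w_n}{n}<2\qquad\text{and}\qquad\limsup_{n\to\infty}n\hat\lambda_n<2,\tag{3}$$
*unless both $\liminf w_n/n\le2$ and $\limsup w_n/n=\infty$. In particular, (3) holds for all $S$-numbers and all $U$-numbers in Mahler's classification.*

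Our second result involves no condition on the exponents $w_n$.

**Theorem 2.** *Let $\xi$ be any transcendental real number and let $0<\eta\le1/10$. Each of the sets*
$$\{n:\ \hat w_n\ge(2-\eta)n\}\qquad\text{and}\qquad\{n:\ 1/\hat\lambda_n\le(1+\eta)n/2\}$$
*has upper asymptotic density at most $3\eta$.*

For instance, $\hat w_n<1.9\,n$ for at least seventy per cent of the degrees. Also, for any function $\psi(n)=o(n)$, the bounds $\hat w_n\le2n-\psi(n)$ and $1/\hat\lambda_n\ge n/2+\psi(n)$ hold on a set of density one. Theorem 2 rests on the following inequalities.

**Proposition 1.** *For all integers $1\le n<N$, we have*
$$\frac{N-n}{\hat w_n+1}+\frac{2n}{\hat w_N+1}\ge1\qquad\text{and}\qquad\hat\lambda_{N-1}(\hat w_N-1)\le2 .$$

Since $\hat\lambda_n\le\hat\lambda_{n-1}$, the second inequality shows that in *every* degree
$$\hat w_n\le\sqrt2\,n\qquad\text{or}\qquad1/\hat\lambda_n\ge n/\sqrt2-1/2 .$$

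By transference, we improve parts (i) and (ii) of the Corollary in [4], as well as the exponent of approximation by algebraic integers obtained in [7].

**Corollary 2.** *Let $\xi$ be a transcendental real number and let $0<\eta\le1/10$. The following assertions hold for all $n$ outside a set of upper density at most $6\eta$.*

*(i) For every real $\theta$, infinitely many $P\in\mathbf Z[T]$ of degree at most $n$ satisfy*
$$|P(\xi)+\theta|\le H(P)^{-(1+\eta)n/2}.$$

*(ii) For all real $\theta_1,\dots,\theta_n$, infinitely many integers $q$ satisfy*
$$\max_{1\le j\le n}\|q\xi^j+\theta_j\|\le|q|^{-1/((2-\eta)n)},$$
*where $\|\cdot\|$ is the distance to the nearest integer.*

*(iii) Infinitely many algebraic integers $\alpha$ of degree at most $n+1$ satisfy*
$$|\xi-\alpha|\le H(\alpha)^{-1-(1+\eta)n/2}.$$

*If $\xi$ satisfies (3), then for some $\eta=\eta(\xi)>0$ these assertions hold for all large $n$.*

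We do not obtain a linear saving for all $\xi$ and all $n$ at once. That problem remains open here, and Section 7 describes the case that escapes us.

Section 2 contains the lemmas on polynomials, the essential one being Lemma 3. Section 3 passes from simultaneous to polynomial approximation. Theorem 1 is proved in Section 4, Proposition 1 and Theorem 2 in Section 5, and the Corollaries in Section 6.

## 2. Small polynomials and their relations.

Implied constants depend only on $\xi$, on the degrees and on the exponents that have been fixed. For a non-zero $P\in\mathbf Z[T]$, let $h(P)$ be the logarithm of its Mahler measure, and put
$$v(P)=-\log|P(\xi)|.$$
Both $h$ and $v$ are additive on products. Moreover $h(P)\ge0$ and $h(P)=\log H(P)+O(1)$; see [3, Appendix A].

"Irreducible" will mean non-constant and irreducible in $\mathbf Z[T]$, and "coprime" will mean coprime in $\mathbf Q[T]$. We shall often use the fact that, if $R$ is irreducible and $h(P)<h(R)$, then $P$ and $R$ are coprime.

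Let $F_1,\dots,F_d$ have degree less than $d$, with $H(F_i)\le H_i$ and $|F_i(\xi)|\le\varepsilon H_i$. The determinant of their coefficients is unchanged when the constant terms are replaced by the values at $\xi$. Hence
$$|\det(F_1,\dots,F_d)|\ll\varepsilon H_1\cdots H_d.\tag{4}$$
For the Sylvester determinant, this gives the classical inequality
$$\min\{v(P),v(Q)\}\le(\deg Q)\,h(P)+(\deg P)\,h(Q)+O(1)\tag{5}$$
for non-zero coprime $P,Q\in\mathbf Z[T]$. It is trivially true if one of them is constant.

For $w>0$, let $\mathcal R_n(w)$ be the set of irreducible $R$ of degree at most $n$ such that $v(R)>w\,h(R)$. The first lemma is standard.

**Lemma 1.** *(i) If $0<w<w_n$, then $\mathcal R_n(w)$ is infinite.*

*(ii) If $0<w<\hat w_n$, then for every large $t$ there is $P\in\mathbf Z[T]$ of degree exactly $n$ with $h(P)<t$ and $v(P)\ge wt$. It can be chosen with a factor in $\mathcal R_n(w)$ whose height tends to infinity with $t$.*

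*Proof.* The function $v-wh$ is additive, non-positive on non-zero constants, and bounded on polynomials of bounded degree and height. If it tends to infinity along a family of polynomials of degree at most $n$, these polynomials therefore have factors in $\mathcal R_n(w)$ whose heights tend to infinity. This proves (i).

For (ii), fix $w<w'<\hat w_n$. For large $t$ there is a non-zero $P$ of degree at most $n$ with $h(P)<t$ and $v(P)\ge w't$. Multiply it by a power of $T$ to reach degree $n$. This preserves $h$ and changes $v$ by $O(1)$. Then $v(P)\ge wt$ and $v(P)-wh(P)\ge(w'-w)t-O(1)$, so the preceding remark applies. ∎

For a vector $\mathbf A$ of integer polynomials, let $H(\mathbf A)$ be the largest height of its entries. We call $\mathbf A$ primitive if all their coefficients together have greatest common divisor $1$.

**Lemma 2.** *Let $\mathbf A$ be primitive and let $d\ge0$. The integer vectors in the space*
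$$\{C\mathbf A:\ C\in\mathbf Q[T],\ \deg C<d\}$$
*form a lattice of covolume $\gg H(\mathbf A)^d$.*

*Proof.* By Gauss's lemma, $C\mathbf A$ is integral only when $C$ is. By the additivity of $h$, every non-zero vector of the lattice has norm $\gg H(\mathbf A)$. Minkowski's first theorem gives the result. For $d=0$ the covolume is $1$ by convention. ∎

We combine this with a familiar fact. If an integer matrix has linearly independent rows, then the covolume of the lattice of integer vectors in its kernel is at most the Euclidean norm of the vector of its maximal minors.

Determinants formed from multiples of several small polynomials were used by Poëls [10]. The new point in the next lemma is to compare such determinants with the height of a relation, rather than with $1$. The relation in question is the first member of a $\mu$-basis in the sense of [6].

**Lemma 3.** *Let $P_0,P_1,P_2\in\mathbf Z[T]$ be non-zero, of degree at most $n$, with $h(P_i)\le t$. Suppose that $\deg P_1=n$ and that $P_1,P_2$ are coprime. Among the non-zero solutions of*
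$$A_0P_0+A_1P_1+A_2P_2=0,\tag{6}$$
*choose a primitive $\mathbf A=(A_0,A_1,A_2)$ for which $a=\max\deg A_i$ is least. Then $a\le n/2$, the polynomial $A_0$ is non-zero, and*
$$(n-2a)\log H(\mathbf A)\le(2n-a-1)\,t-\min_i v(P_i)+O(1).$$

*Proof.* For $b=\lfloor n/2\rfloor$ we have $3(b+1)>n+b+1$. So (6) has a non-zero solution of degree at most $b$, and $a\le n/2$. If $A_0$ were zero, $P_1$ would divide $A_2$, which forces $\mathbf A=0$. By minimality, the entries of $\mathbf A$ have no common factor.

Consider the map $\Phi(\mathbf B)=B_0P_0+B_1P_1+B_2P_2$. It sends triples of rational polynomials of degree less than $n-a$ to polynomials of degree less than $2n-a$.

Let $\mathbf B\in\ker\Phi$. The cross product $\mathbf A\times\mathbf B$ is proportional to $(P_0,P_1,P_2)$ over $\mathbf Q(T)$. As $P_1$ and $P_2$ are coprime, the factor of proportionality is a polynomial. The entries of $\mathbf A\times\mathbf B$ have degree less than $n=\deg P_1$, so this factor is zero. Hence $\mathbf B=C\mathbf A$ for a polynomial $C$, and
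$$\ker\Phi=\{C\mathbf A:\ \deg C<n-2a\}.$$

The rank of $\Phi$ is thus $3(n-a)-(n-2a)=2n-a$, so $\Phi$ is surjective. By Lemma 2 and the remark following it, some maximal minor of $\Phi$ has absolute value $\gg H(\mathbf A)^{n-2a}$.

On the other hand, each maximal minor is the determinant of $2n-a$ polynomials of the form $T^jP_i$. By (4), it is
$$\ll e^{(2n-a-1)t}\max_i|P_i(\xi)|.$$
Comparing the two estimates proves the lemma. ∎

## 3. From simultaneous to polynomial approximation.

The method of this section goes back to [7, 8] and was developed in [1, 11]. Inequalities like (9) below are due to Schleischitz [13]. We prove the form that we need.

**Lemma 4.** *Let $n<N<2n$, and suppose that $\hat\lambda_N>1/(n+1)$. Then*
$$\frac{2n-N}{\hat w_n+1}+(N-n)\hat\lambda_N\le1 .$$

*Proof.* Put $k=N-n$ and fix $\lambda$ with $1/(n+1)<\lambda<\hat\lambda_N$. Then $\lambda(N-j+1)>1$ for $1\le j\le k$.

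For large $X$, let $x\in\mathbf Z^{N+1}$ be a non-zero solution of (1) in degree $N$. Put $Y=|x_0|$ and $L=X^{-\lambda}$, so that $1\le Y\le X$. We regard $x$ as the linear form $T^i\mapsto x_i$ on polynomials of degree at most $N$. Thus
$$x(F)=x_0F(\xi)+O(H(F)L).\tag{7}$$

For $1\le j\le k+1$, let $M_j$ be the matrix of the $j$ forms $G\mapsto x(T^iG)$, $0\le i<j$, on polynomials of degree at most $N-j+1$. Subtracting from each row $\xi$ times the preceding one, we see that its minors of order $j$ are $\ll YL^{j-1}$.

Say that $Q$ is a *recurrence of order $j$* if $Q$ is primitive, $\deg Q\le j$, and $x(QG)=0$ whenever $\deg G\le N-j$. Suppose that such a $Q$ exists with $1\le j\le k$, and that $M_j$ has rank $j$. By a dimension count, the kernel of $M_j$ consists of the $CQ$ with $\deg C<N-2j+2$. Lemma 2 then gives
$$H(Q)^{N-2j+2}\ll YL^{j-1}.\tag{8}$$

We first show that
$$w_k\le1/\lambda.\tag{9}$$
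Otherwise Lemma 1 (i) provides $\mu>1/\lambda$ and irreducible polynomials $Q$, of some degree $j\le k$ and of arbitrarily large height $H$, with $|Q(\xi)|\ll H^{-\mu}$. Choose $X$ with $X^\lambda=cH$, where $c$ is a large constant. By (7), the integers $x(T^iQ)$, $0\le i\le N-j$, have absolute value less than $1$ when $H$ is large. So $Q$ is a recurrence of order $j$.

Then $x$ induces a non-zero linear form on the field $\mathbf Q[T]/(Q)$. The pairing $(F,G)\mapsto x(FG)$ on this field is non-degenerate, so $M_j$ has rank $j$. Now (8) gives $H^{N-j+1}\ll H^{1/\lambda}$, a contradiction. This proves (9).

We next show that $M_{k+1}$ has rank $k+1$ for all large $X$. If it does not, there is a recurrence of order $k$. Take a recurrence $Q$ of least order $j$. We have $j\ge1$ because $x\ne0$, and $M_j$ has rank $j$ by minimality.

Since $L\le Y^{-\lambda}$ and $1-(j-1)\lambda<\lambda(N-2j+2)$, it follows from (8) that $H(Q)\ll Y^{\lambda'}$ for a fixed $\lambda'$ with $0<\lambda'<\lambda$. As $x(Q)=0$, (7) gives
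$$|Q(\xi)|\ll H(Q)L/Y\ll X^{\lambda'-\lambda}H(Q)^{-1/\lambda'} .$$
If this happened for arbitrarily large $X$, we would have $w_k\ge1/\lambda'$, contrary to (9).

For large $X$, the integer kernel of $M_{k+1}$ is therefore a lattice of polynomials of degree at most $n$, of rank $d=2n-N$ and covolume $\ll YL^k$. This covolume is at least $1$, so $k\lambda\le1$. In fact $k\lambda<1$, since $\lambda$ may be slightly increased.

On the real span of the lattice we have $|P(\xi)|\ll H(P)L/Y$, by (7). Define $H$ by $H^d=XL^k$. In this span, the convex body
$$H(P)\le cH,\qquad|P(\xi)|\le cHL/X$$
has volume $\gg c^dH^dY/X=c^dYL^k$. For a large constant $c$, Minkowski's theorem yields a non-zero integer polynomial with $H(P)\ll H$ and $|P(\xi)|\ll H/X$.

As $H=X^{(1-k\lambda)/d}$ takes all large values, we obtain $\hat w_n+1\ge d/(1-k\lambda)$. It remains to let $\lambda$ tend to $\hat\lambda_N$. ∎

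## 4. Proof of Theorem 1.

Fix $0<w<\hat w_n$ and put
$$\Delta=2n-w,\qquad\mathcal R=\mathcal R_n(w).$$
By (2) we have $\Delta>1$. It suffices to prove that $w_n\ge n^2/(25\Delta)$. This is clear if $25\Delta\ge n$, since $w_n\ge n$. So we assume that
$$25\Delta<n,\tag{10}$$
which implies $n>25$.

We begin by attaching to each large element of $\mathcal R$ a polynomial of low degree that is very small at $\xi$.

**Proposition 2.** *Assume (10). For every $R\in\mathcal R$ with $t=h(R)$ large, there are a real number $r\in[\Delta,5\Delta]$ and a non-zero $A\in\mathbf Z[T]$ such that*
$$\deg A\le r,\qquad h(A)\le\frac{rt}{n},\qquad v(A)\ge\frac9{20}\,rt.$$
*In particular, $w_k\ge9n/20$ for $k=\lfloor5\Delta\rfloor$.*

*Proof.* Put $P_2=R$. Apply Lemma 1 (ii) at $t$ to obtain $P_1$, and at $(1-2\Delta/n)t$ to obtain $P_0$. Both are coprime to $R$. We have $v(P_1),v(P_2)\ge(2n-\Delta)t$ and
$$v(P_0)\ge w(1-2\Delta/n)t\ge(2n-5\Delta)t.$$
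Inequality (5) for $P_0$ and $R$ gives
$$\min\{v(P_0),v(R)\}\le(2n-2\Delta)t+O(1).$$
For large $t$ this minimum must be $v(P_0)$. Thus $v(P_0)$ is the least of the three numbers $v(P_i)$, and
$$v(P_0)=(2n-r)t\qquad\text{with}\quad2\Delta-o(1)\le r\le5\Delta .$$

Take $\mathbf A$ and $a$ as in Lemma 3, and put $g=\log H(\mathbf A)$. That lemma gives
$$0\le(n-2a)g\le(r-a-1)t+O(1).$$
Hence $a<r$ for large $t$. Since $2r<n$, we have $n-2a>0$ and $(r-a)/(n-2a)\le r/n$. It follows that
$$g\le\frac{(r-1)t}{n}+O(1).$$
The non-zero polynomial $A=A_0$ therefore satisfies the first two inequalities when $t$ is large.

Finally, we evaluate (6) at $\xi$ and obtain
$$v(A_0)\ge\min\{v(P_1),v(P_2)\}-v(P_0)-g-O(1)\ge\Bigl(r-\Delta-\frac rn\Bigr)t-O(1).$$
Here $\Delta\le r/2+o(1)$ and $n>25$. The right-hand side is thus at least $(23/50-o(1))\,rt$, which proves the third inequality. The last assertion follows because $\mathcal R$ is infinite. ∎

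We now show, by an argument in the manner of Gelfond's criterion, that the heights of the elements of $\mathcal R$ have large gaps.

By Proposition 2 and Lemma 1 (i), there are irreducible polynomials $Q$ with $\deg Q\le5\Delta$, with $y=h(Q)$ arbitrarily large, and with $v(Q)>2ny/5$. The set $h(\mathcal R)$ is discrete and unbounded. Let $t<t'$ be its consecutive elements for which
$$\frac{5\Delta t}{n}<y\le\frac{5\Delta t'}{n}.$$
Then $t$ tends to infinity with $y$.

Take $A$ and $r$ from Proposition 2, for an element of $\mathcal R$ on which $h$ equals $t$. Since $h(A)<y$, the polynomials $A$ and $Q$ are coprime, and (5) gives
$$\min\{v(A),v(Q)\}\le5\Delta\frac{rt}{n}+ry+O(1)\le2ry+O(1).$$
By (10) we have $2r\le10\Delta<2n/5$. So the minimum is $v(A)$ when $y$ is large. Consequently
$$\frac9{20}\,t\le2y+O(1)\le\frac{10\Delta t'}{n}+O(1),$$
that is,
$$\frac{t'}{t}\ge\frac{9n}{200\Delta}-o(1).\tag{11}$$

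It remains to convert this gap into a lower bound for $w_n$. Choose $R'\in\mathcal R$ with $h(R')=t'$. Lemma 1 (ii) at $t'$ gives a polynomial $P=RC$ of degree $n$ with $h(P)<t'$ and $v(P)\ge wt'$, where $R\in\mathcal R$ has large height. As $t$ and $t'$ are consecutive, $h(R)\le t$.

Apply (5) to $R$ and to the polynomial given by Lemma 1 (ii) at $h(R)$. This yields
$$w\,h(R)\le(n+\deg R)\,h(R)+O(1).$$
Since $\deg R$ takes finitely many values, we get $\deg R\ge w-n$ once $h(R)$ is large. Hence $\deg C\le\Delta$.

Next, (5) for the coprime polynomials $C$ and $R'$ gives
$$\min\{v(C),v(R')\}\le(n+\Delta)t'+O(1).$$
We have $v(R')>wt'$ and $w>n+\Delta$, so the minimum is $v(C)$. Using (10) and (11), we conclude that
$$v(R)=v(P)-v(C)\ge(n-2\Delta)t'-O(1)\ge\Bigl(\frac{23}{25}\cdot\frac{9}{200}\cdot\frac{n^2}{\Delta}-o(1)\Bigr)h(R).$$
The numerical factor is $207/5000>1/25$, and $h(R)$ is arbitrarily large. Hence $w_n\ge n^2/(25\Delta)$. Letting $w$ tend to $\hat w_n$ proves Theorem 1. ∎

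## 5. Proof of Proposition 1 and of Theorem 2.

Fix $1<w<\hat w_N$. By Lemma 1, for arbitrarily large $H$ there are coprime $P,R\in\mathbf Z[T]$ with $\deg P=N\ge\deg R$, with heights $\ll H$, and with $|P(\xi)|,|R(\xi)|\ll H^{-w}$. Form their Bezoutian
$$\frac{P(T)R(U)-P(U)R(T)}{T-U}=\sum_{i=0}^{N-1}B_i(T)\,U^i .$$

The $B_i$ are integer polynomials of degree less than $N$. By Bézout's classical formula, their determinant is the resultant of $P$ and $R$, up to sign and a power of the leading coefficient of $P$. They therefore form a basis of the polynomials of degree less than $N$.

At $T=\xi$, the numerator has coefficients $\ll H^{1-w}$, and so does its quotient by $\xi-U$. Thus
$$H(B_i)\ll H^2,\qquad|B_i(\xi)|\ll H^{1-w}.\tag{12}$$

Let $0<u<\hat w_n$, and define $Y$ by $Y^{1+u}=H^{1+w}$. There is a non-zero integer polynomial $F$ of degree at most $n$ with $H(F)\le Y$ and $|F(\xi)|\le Y^{-u}$. Complete $F,TF,\dots,T^{N-n-1}F$ to a basis by means of $n$ of the $B_i$. By (4) and (12),
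$$1\ll Y^{N-n}H^{2n}H^{-1-w}.$$
Hence
$$\frac{N-n}{1+u}+\frac{2n}{1+w}\ge1 .$$
Letting $u$ and $w$ tend to $\hat w_n$ and $\hat w_N$ gives the first inequality of Proposition 1.

Now let $0<\lambda<\hat\lambda_{N-1}$. Take a non-zero solution $x$ of (1) in degree $N-1$, with $X=cH^{w-1}$ for a small constant $c>0$. One of the integers $x(B_i)$ is non-zero. By (7) and (12),
$$1\ll XH^{1-w}+X^{-\lambda}H^2=c+X^{-\lambda}H^2 ,$$
with an implied constant independent of $c$. For $c$ small enough, it follows that $\lambda(w-1)\le2$. This gives the second inequality. ∎

We turn to Theorem 2. Let $E$ be either of the two sets in its statement, and put
$$f(\rho)=3-\rho-\frac2\rho=\Bigl(1-\frac1\rho\Bigr)(2-\rho).$$
We claim that, if $n,N\in E$ and $1<\rho=N/n\le7/4$, then
$$f(\rho)\le\eta+O(1/n),\tag{13}$$
with an absolute implied constant.

For the first set, the first inequality of Proposition 1 gives $\rho-1+2/\rho\ge2-\eta$, which is (13).

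For the second set, we have
$$\hat\lambda_N\ge\frac{2}{(1+\eta)N}\ge\frac{80}{77n}>\frac1{n+1},$$
so Lemma 4 applies. The second inequality of Proposition 1 gives $\hat w_n+1\le2/\hat\lambda_n+2\le(1+\eta)n+2$. Therefore
$$\frac{2n-N}{(1+\eta)n+2}+\frac{2(N-n)}{(1+\eta)N}\le1 .$$
Multiplying by $1+\eta$ gives $4-\rho-2/\rho\le1+\eta+O(1/n)$, which is again (13).

Put $\rho_1=(1-5\eta/4)^{-1}$, so that $\rho_1\le8/7$. We have
$$f(\rho_1)\ge\frac{5\eta}{4}\cdot\frac67=\frac{15\eta}{14},\qquad f(7/4)=\frac3{28}\ge\frac{15\eta}{14}.$$
Since $f$ is concave, $f\ge15\eta/14$ on $[\rho_1,7/4]$. By (13), the ratio of two large elements of $E$ never lies in this interval.

Let $E(z)$ be the number of elements of $E$ up to $z$. We may assume that $E$ is infinite. For large $z$, let $N$ be its largest element not exceeding $z$. All elements of $E$ in $[4N/7,N]$ then exceed $(1-5\eta/4)N$. Hence
$$E(z)\le\frac{5\eta}{4}z+1+E(4z/7).$$
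The upper density $d$ of $E$ thus satisfies $d\le5\eta/4+4d/7$. We conclude that $d\le35\eta/12<3\eta$. ∎

## 6. The Corollaries.

*Proof of Corollary 1.* Lemma 1 and (5) give at once
$$\min\{w_m,\hat w_n\}\le m+n\qquad(m,n\ge1).\tag{14}$$
This is a slightly weakened form of an inequality of Bugeaud and Schleischitz [5].

Suppose that $\hat w_n/n\to2$ along some sequence of degrees. By Theorem 1, $w_n/n\to\infty$ along this sequence. Let $m$ be the largest integer less than $\hat w_n-n$. Then $m/n\to1$, and (14) gives $w_m\le m+n$. Hence $\liminf w_m/m\le2$. Outside the excluded case, the first inequality of (3) therefore holds.

We deduce the second inequality from the first. Assume that $\hat w_n\le(2-4e)n$ for all large $n$, where $0<e\le1/4$. For large $N$, take $n=\lceil(1+e)N/2\rceil$. If $\hat\lambda_N\le1/(n+1)$, then $N\hat\lambda_N\le2/(1+e)$. Otherwise Lemma 4 gives
$$\frac{e}{(1-2e)(1+e)}+\frac{1-e}{2}\,N\hat\lambda_N\le1+o(1),$$
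and the first term is at least $e+e^2$. In both cases $N\hat\lambda_N\le2-2e^2+o(1)$.

Finally, $\limsup w_n/n$ is finite for an $S$-number, and $w_n$ is eventually infinite for a $U$-number. Neither falls under the excluded case. ∎

*Proof of Corollary 2.* By Theorem 2, outside a set of upper density at most $6\eta$ we have
$$1/\hat\lambda_n>(1+\eta)n/2\qquad\text{and}\qquad\hat w_n<(2-\eta)n.\tag{15}$$
Under (3), these inequalities hold for all large $n$ if $\eta$ is small enough.

Apply the Theorem of [4] to the row matrix $(\xi,\dots,\xi^n)$ and to its transpose. It shows that, for every target, the inhomogeneous exponents in (i) and (ii) are at least $1/\hat\lambda_n$ and $1/\hat w_n$, respectively. Together with (15), this gives infinitely many solutions, unless the target is attained exactly. In that case we add to the exact solution the homogeneous solutions provided by the box principle.

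For (iii), we use Lemma 1 of [7]. It implies that, for each $\lambda>\hat\lambda_n$, infinitely many algebraic integers $\alpha$ of degree at most $n+1$ satisfy $|\xi-\alpha|\ll H(\alpha)^{-1-1/\lambda}$. The strict inequality in (15) absorbs the implied constant. ∎

## 7. The remaining case.

We have not decided whether $\hat w_n\le(2-c)n$ holds for all $\xi$ and $n$ with an absolute constant $c>0$. Our results do restrict the possible exceptions. Suppose that $\hat w_n>(2-\eta)n$ with $0<\eta<1/25$, so that $\eta n>1$ by (2). Then Proposition 2, inequality (14) and Theorem 1 give
$$w_{\lfloor5\eta n\rfloor}\ge\frac{9n}{20},\qquad w_{\lfloor(1-\eta)n\rfloor}\le2n,\qquad w_n\ge\frac{n}{25\eta}.$$
For small $\eta$, Mahler's exponents must thus be very large in low degree, stay of order $n$ almost up to degree $n$, and then jump again. The difficulty lies in the gaps (11). Within such a gap the small polynomials may all share one irreducible factor, and Lemma 3 is then unavailable.

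The exceptional numbers form a small set. By Bernik's theorem [2], the set where $w_k\ge w$ has Hausdorff dimension $(k+1)/(w+1)$, for $w\ge k$. The first inequality above therefore gives
$$\dim\{\xi:\ \hat w_n(\xi)>(2-\eta)n\}\le14\eta\qquad(0<\eta<1/25,\ n\ge1).$$
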